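# Generic vanishing in the middle degree and an isogeny Torelli theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a smooth projective variety finite over an abelian variety, we prove a generic vanishing theorem for the middle cohomology supported on divisors. We deduce that a complex curve of genus at least two is determined by the isogeny classes of the Jacobians of its homology covers. We also bound Picard numbers in abelian towers.

## 1. Introduction

The purpose of this note is to prove an analogue of the generic vanishing theorem of Liu, Maxim and Wang [LMW] in the middle degree, and to use it to recover a curve from isogeny classes.

Let $C$ be a smooth projective complex curve of genus $g\ge2$. Without its polarization, the Jacobian does not determine $C$ [Ho]. One may ask whether the Jacobians of the étale covers of $C$ do, even when they are known only up to isogeny. Write $C[m]$ for the étale cover with group $H_1(C,\mathbb Z/m)$. Its Jacobian has dimension $(g-1)m^{2g}+1$.

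**Theorem 1.1.** *Let $C_1,C_2$ be non-isomorphic smooth projective complex curves of genus $g\geq 2$, and let $\ell$ be a prime. As $m$ runs over the powers of $\ell$, the largest common isogeny factor of $\operatorname{Jac}C_1[m]$ and $\operatorname{Jac}C_2[m]$ has dimension $O(m^{2g-2})$.*

**Corollary 1.2.** *Let $C_1,C_2$ have genus at least two. If $\operatorname{Jac}C_1[m]$ and $\operatorname{Jac}C_2[m]$ are isogenous for infinitely many powers $m$ of $\ell$, then $C_1\cong C_2$. In particular, $C_1\cong C_2$ if there is an isomorphism of their fundamental groups, or of the profinite completions, under which corresponding finite covers have isogenous Jacobians.*

The last assertion answers a question which we attribute, from memory, to Prasad and Rajan [PR]. The isogenies need not respect polarizations, deck transformations, fields of definition, or one another.

The closest results known to us use more structure. Over finite fields, curves are recovered from matched twisted $L$-functions [BV]; see also [BKT]. Over $\mathbb C$, the generic Torelli theorem of [LLS] uses the variation of the curve in moduli.

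Theorem 1.1 comes from a statement about twisted cohomology. Let $f:X\to A$ be a finite morphism from a connected smooth projective variety of dimension $n\ge1$ to an abelian variety of dimension $b$. A torsion point $\alpha$ of $T=\operatorname{Pic}^0(A)$ defines a rank one local system on $X$, with cohomology $H^*(X,\alpha)$. Let $N^1$ denote the subspace of classes vanishing on some dense Zariski open subset, and put
$$\Sigma(f)=\{\alpha\in T_{\rm tors}\mid N^1H^n(X,\alpha)\ne0\}.$$
We use the condition
$$\operatorname{codim}\{\alpha\in T\mid H^i(X,\omega_X\otimes f^*\alpha)\neq0\}>i\qquad\text{for }0<i<b.\tag{R}$$
It is automatic when $A$ is simple, since these loci are finite unions of translates of proper abelian subvarieties [GL].

**Theorem 1.3.** *Let $f$ be finite and satisfy (R).*

1. *For every prime $\ell$, the set $\Sigma(f)\cap T[\ell^\infty]$ lies in a finite union of proper closed subgroups of $T$.*
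2. *If $A$ is simple, then $\Sigma(f)$ is finite.*

**Corollary 1.4.** *Let $f:X\to A$ be any morphism from a smooth projective variety to a simple abelian variety. Let $X'$ run over the pullbacks of $X$ by all isogenies onto $A$.*

1. *If $f$ is finite, then $\dim N^1H^*(X',\mathbb Q)$ is bounded. Hence so is the rank of the group of cycle classes in every codimension.*
2. *If $\dim f(X)\ge2$, the Picard numbers of the $X'$ are bounded if and only if $f$ contracts no divisor to a point.*

**Remark 1.5.** Hodge numbers in abelian towers are well understood [Bu], and typically grow like the degree. Picard numbers have been studied for Fermat surfaces [Ao] and for elliptic surfaces [Si, El]. For an arbitrary surface finite over an abelian variety, we know of no earlier bound of smaller order than $h^{1,1}$. We do not prove that the whole of $\Sigma(f)$ fails to be Zariski dense when $A$ is not simple.

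As in [LMW], we treat all covers at once over the character torus and deduce finiteness from generic vanishing. We prove generic vanishing modulo primes, and convert this into finiteness through torsion-translated subtori. In the middle degree the cohomology itself does not vanish. What vanishes generically is the largest Frobenius-stable part of the Hodge subspace $F^1$.

That obstruction is used for individual varieties in [CS]. To control it in families, we combine the argument for Kodaira vanishing in [DI] with the Fourier–Mukai bundles of [Ha]. Section 3 draws on the Galois-theoretic approach to the Manin–Mumford theorem [Hi].

Section 2 contains preliminaries. Section 3 derives finiteness from a generic vanishing assumption modulo $p$, and Section 4 verifies that assumption. The results above are proved in Section 5, and examples follow in Section 6.

## 2. Algebraic preliminaries

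Let $A$ and $T$ be dual abelian varieties of dimension $b$ over an algebraically closed field $k$ of characteristic $p$. Let $L$ be a symmetric ample line bundle on $T$. Degrees are taken with respect to $L$.

**Lemma 2.1.** *Let $Y\subset T$ be an effective divisor, numerically equivalent to $L^e$, which contains a finite subgroup $H$. Put $\delta=e^b\deg T$. There is a proper abelian subvariety $B\subset T$ with $\deg B\le\delta$ and $[H:H\cap B]\le\delta^2$.*

*Proof.* By Bézout's inequality, the components of any intersection of translates of $Y$ have total degree at most $\delta$. Let $V$ be a component of the non-empty set $Z=\bigcap_{h\in H}(Y+h)$, and let $S$ be its stabilizer. Since $H$ permutes the components of $Z$, we have $[H:H\cap S]\le\delta$.

The set $\bigcap_{v\in V}(Z-v)$ contains $S$. If one of its components $V'$ meets $S$, then $V'+V$ is an irreducible subset of $Z$ containing $V$, so $V'\subset S$. Thus the components of $S$ have total degree at most $\delta$. Take $B=S^\circ$. ∎

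Let $\mathcal P$ be the Poincaré bundle. For $q,m\ge1$, consider the vector bundle
$$E_{q,m}=\mathrm{pr}_{A*}(\mathcal P^q\otimes L^m)$$
on $A$. Let $\lambda:T\to A$ be the polarization defined by $L$.

**Lemma 2.2.** *Assume $p\nmid m\deg\lambda$. Then $H^j(A,E_{q,m})=0$ for $j\ne b$. Moreover, let $\mathcal F$ be a coherent sheaf on $A$ with an exact sequence*
$$\mathcal E_b\to\dots\to\mathcal E_0\to\lambda^*\mathcal F\to0,$$
*where each $\mathcal E_i$ is a sum of bundles $L^{-t}$ with $t\le c$. If $cm<q^2$, then $H^j(A,\mathcal F\otimes E_{q,m}^\vee)=0$ for $j>0$.*

*Proof.* The isogeny $\psi=\lambda\circ[m]$ has degree prime to $p$, so $\psi^*$ is injective on cohomology. By [Mu, Proposition 3.11], $\psi^*E_{1,m}$ is a sum of copies of $L^{-m}$. As $E_{q,m}=[q]^*E_{1,m}$, the bundle $\psi^*E_{q,m}$ is a sum of copies of $L^{-mq^2}$. This proves the first claim.

It also shows that $\psi^*(\mathcal F\otimes E_{q,m}^\vee)$ has a partial resolution of length $b$ by sums of the ample bundles $L^{mq^2-tm^2}$. These have no higher cohomology, which proves the second claim. ∎

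**Remark 2.3.** Give the basis vectors of $k^r$ integer weights, and let $F^a$ be the span of those of weight at least $a$. Let $S\subset k^r$ have Plücker vector $\xi$. We use three elementary operations, each valid whenever its output is non-zero.

- Let $(p)$ denote the coordinatewise $p$-th power. For a matrix $\Phi$, the Plücker vector of $\Phi S^{(p)}$ is $(\bigwedge\Phi)\,\xi^{(p)}$.
- The Plücker vector of $S\cap\{x_i=0\}$ is the contraction of $\xi$ with $x_i$.
- The Plücker vector of $\operatorname{gr}_FS$ is the part of $\xi$ of lowest total weight.

## 3. Torsion points and finiteness

Now let $T$ be an abelian variety of dimension $b$ over a number field $K$, with a symmetric ample line bundle $L$. For each large prime $p$, fix a place of $\overline K$ above $p$, with geometric reduction $T_p$. Torsion points of order prime to $p$ are identified with their reductions.

**Assumption 1.** In this section, $\Sigma\subset T(\overline K)_{\rm tors}$ has the following two properties.

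- **(GS)** *Galois stability.* If $x\in\Sigma$, then $\Sigma$ contains the Galois conjugates of $x$ and all generators of $\langle x\rangle$.
- **(GV)** *Generic vanishing.* There is a constant $c$ such that, for all large $p$, the points of $\Sigma$ of order prime to $p$ lie on a divisor of $T_p$ in some $|L^e|$ with $1\le e\le p^c$.

Both properties survive finite extension of $K$. For an integer $d$, let $\omega(d)$ be two plus the number of its distinct prime factors.

**Lemma 3.1.** *There is an integer $c'$ with the following property. For large $p$ and any $\omega\ge2$, put $\Delta=(p\omega)^{c'}$. There is a list of at most $\Delta$ pairs $(B,t)$ such that:*

1. *$B\subset T_p$ is a proper abelian subvariety with $\deg B\le\Delta$, and $1\le t\le\Delta$;*
2. *every $x\in\Sigma$ of order $d$, with $p\nmid d$ and $\omega(d)\le\omega$, satisfies $tx\in B$ for some pair in the list.*

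*Proof.* The divisor in (GV) contains all generators of $\langle x\rangle$. By [Iw], consecutive integers prime to $d$ differ by $O(\omega^3)$. So a sum of $O(\omega^3)$ translates of that divisor contains $\langle x\rangle$. Lemma 2.1 gives a pair $(B,t)$ of size polynomial in $p\omega$.

It remains to count the $B$ of degree at most $\delta$. The orthogonal projector onto $B$, multiplied by $\chi(L|_B)^2\le\delta^2$, is an endomorphism with image $B$. The Rosati trace form is integral and positive definite on $\operatorname{End}(T_p)$, which has rank at most $4b^2$. The number of these endomorphisms is therefore polynomial in $\delta$, uniformly in $p$. ∎

**Lemma 3.2.** *Fix $\ell\ne p$ and proper abelian subvarieties $B_1,\dots,B_h\subset T_p$. The points of $T[\ell^\infty]$ whose Galois orbits lie in $\bigcup B_i$ belong to a finite union of proper closed subgroups of $T$.*

*Proof.* Let $G$ be the image of Galois on the $\ell$-adic Tate module, with Haar probability measure. After extending $K$, its Zariski closure is connected. Let $\Lambda$ be the $\mathbb Z_\ell$-span of $G$.

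A non-zero linear form $u$ on $\Lambda$ vanishes on no open subset of $G$, so its zero set in $G$ has measure zero. Hence the measure of $\{u\equiv0\bmod\ell^j\}$ tends to zero as $j\to\infty$. By compactness, the convergence is uniform over primitive forms $u$. So there is $j$ such that the span of any subset of $G$ of measure at least $1/h$ contains $\ell^j\Lambda$.

Suppose $Gy\subset\bigcup B_i$. For some $i$, the set $\{\sigma\mid\sigma y\in B_i\}$ has measure at least $1/h$. Then $\ell^jy$ belongs to the largest Galois submodule $H_i$ of $B_i[\ell^\infty]$.

The divisible part of $H_i$ has finite index, and corresponds to a Galois-stable subspace $V\subset V_\ell B_i$. By Faltings' theorems on semisimplicity and endomorphisms [Fa1], $V$ is the image of an element $v\in\operatorname{End}(T)\otimes\mathbb Q_\ell$. Let
$$I=\ker\big(\operatorname{End}(T)\to\operatorname{Hom}(T_p,T_p/B_i)\big).$$
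Then $v\in I\otimes\mathbb Q_\ell$. The images of the elements of $I$ span an abelian subvariety of $T$. It is proper, because it reduces into $B_i$, and its rational Tate module contains $V$. Thus $H_i$ lies in a proper closed subgroup. ∎

**Lemma 3.3.** *Assume that $T$ is geometrically simple. Let $H$ be a finite subgroup of order prime to $p$, stable under $\operatorname{Gal}(\overline K/K')$ for a finite extension $K'/K$. If $H$ lies in a proper abelian subvariety $B\subset T_p$, then*
$$|H|\le c\,([K':K]\deg B)^c,$$
*where $c$ depends only on $(T,L,K)$.*

*Proof.* The isogeny theorem of Masser and Wüstholz, in the form [GR, Théorème 1.4], gives an isogeny $T/H\to T$ of degree bounded by a fixed polynomial in $[K':K]$. We obtain an endomorphism $u$ killing $H$, with $\deg u\ll[K':K]^{O(1)}|H|$.

By Hey's theorem, the units of an order in a division algebra over $\mathbb Q$ are cocompact among the real points of norm $\pm1$. After composing $u$ with a unit, we may therefore assume that $c_1(\deg u)^{1/b}L-u^*L$ is ample, for a fixed $c_1$. Ampleness persists under reduction. Hence
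$$|H|\le (u^*L)^{\dim B}\cdot B\ll(\deg u)^{1-1/b}\deg B.$$
The two estimates give the claim. ∎

**Theorem 3.4.** *Under Assumption 1, each $\Sigma\cap T[\ell^\infty]$ lies in a finite union of proper closed subgroups. If $T$ is geometrically simple, $\Sigma$ is finite.*

*Proof.* For the first claim, fix a large $p\ne\ell$ and use Lemma 3.1 with $\omega=3$. Then apply Lemma 3.2 to the points $\Delta!\,x$, for $x\in\Sigma\cap T[\ell^\infty]$.

Now let $T$ be simple. By [Se], after extending $K$, the Galois image on $\prod_\ell T[\ell^\infty]$ is the product of its projections. Let $x\in\Sigma$ have order $d$, and put $\omega=\omega(d)$. Take the least admissible prime $p\nmid d$. Then $p\ll\omega^2$, so $\Delta\le\omega^{O(1)}$. We bound $d$ in three steps.

*The number of prime factors.* For some pair $(B,t)$, the point $y=tx$ satisfies $\sigma y\in B$ with probability at least $1/\Delta$. This probability equals $\prod_\ell P_\ell$, where $P_\ell$ is the corresponding probability for the primary component $y_\ell$. At least $\omega-O(\log\omega)$ of these components are non-zero.

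The Galois module generated by $y_\ell$ is generated by $2b$ conjugates of $y_\ell$. If $P_\ell>1-\frac1{2b}$, some $\sigma$ sends all of them into $B$, so the module lies in $B$. Apply Lemma 3.3 to the sum of these modules. It shows that only $O(\log\omega)$ non-zero components have $P_\ell>1-\frac1{2b}$. Thus
$$\omega^{-O(1)}\le\Big(1-\frac1{2b}\Big)^{\omega-O(\log\omega)}.$$
So $\omega$, $p$ and $\Delta$ are bounded.

*The size of the prime factors.* The orbit of $z=\Delta!\,x$ lies in $B_1\cup\dots\cup B_h$, with $h\le\Delta$. Let $\ell$ divide the order of $z$. Call a subspace of $T[\ell]$ *allowed* if each of its Galois translates lies in some $B_i$. A multiple of $z$ spans an allowed line.

If a subspace $V$ is not allowed, choose $\sigma$ with $\sigma V$ contained in no $B_i$. Every allowed subspace of $V$ then lies in one of the $h$ proper subspaces $V\cap\sigma^{-1}B_i[\ell]$. By induction on dimension, there are at most $h^{2b}$ maximal allowed subspaces. Galois permutes them, so each is stable over an extension of bounded degree. Lemma 3.3 now bounds $\ell$.

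*The exponents.* Only finitely many pairs $(p,\ell)$ remain. Proper closed subgroups of $T$ are finite, so Lemma 3.2 bounds the order of each $z_\ell$. ∎

## 4. Generic vanishing modulo $p$

In this section, $f:X\to A$ is finite, satisfies (R), and is defined over a number field $K$. If $n=b$, we also assume that $f^*:T\to\operatorname{Pic}^0(X)$ is injective.

**Theorem 4.1.** *The set $\Sigma(f)$ satisfies (GV).*

*Proof.* **Step 1: choice of models.** We write $\mathcal P$ also for the pullback of the Poincaré bundle to $X\times T$. Put
$$\mathcal C^a=R\mathrm{pr}_{T*}(\Omega^a_X\otimes\mathcal P).$$

A sheaf $\mathcal F$ on $A$ is *M-regular* if $\{\alpha\mid H^i(\mathcal F\otimes\alpha)\ne0\}$ has codimension greater than $i$ for all $i>0$. The Fourier–Mukai transform of its derived dual is then a torsion-free sheaf placed in degree $b$ [PP, §2].

If $n<b$, condition (R) says that $f_*\omega_X$ is M-regular. If $n=b$, the kernel of the split trace map $f_*\omega_X\to\omega_A$ is M-regular. By duality, in both cases
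$$\mathcal C^0=(\mathcal R\oplus\mathcal R_A)[-n].\tag{1}$$
Here $\mathcal R$ is torsion-free. The sheaf $\mathcal R_A$ is the $n$-th direct image of the Poincaré bundle on $A\times T$, included by $f^*$. It is zero unless $n=b$.

Choose a symmetric ample $L$ and a section $s$ such that all cohomology sheaves of all $\mathcal C^a$ are free on the affine set $T^\circ=\{s\ne0\}$. Call their ranks $h^{a,j}$. On $T^\circ$ the complexes split. After replacing $(L,s)$ by a power, we obtain morphisms
$$\bigoplus_j(L^{-1})^{\oplus h^{a,j}}[-j]\longrightarrow\mathcal C^a\longrightarrow\bigoplus_jL^{\oplus h^{a,j}}[-j]\tag{2}$$
whose composites in both orders, suitably twisted, are multiplication by $s^2$.

Let $r=\sum_ah^{a,n-a}$. From (2) and Serre duality we get classes
$$\eta_i\in H^{n-a_i}(X\times T,\Omega^{a_i}\otimes\mathcal P\otimes L),\qquad
\theta_i\in H^{a_i}(X\times T,\Omega^{n-a_i}\otimes\mathcal P^{-1}\otimes L)$$
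for $1\le i\le r$, with $\langle\eta_i,\theta_j\rangle=s^2\delta_{ij}$. They are bases of the middle Hodge cohomology at every point of $T^\circ$. We call $a_i$ the weight of the index $i$.

Spread out these data over a ring $\mathcal O_K[1/N]$. Include an embedding of $\mathcal R$ in a vector bundle, and resolutions as in Lemma 2.2 for the sheaves $f_*\Omega_X^a$. By generic flatness, their stated properties hold modulo all large $p$. Fix such a $p$, and put $k=\overline{\mathbb F}_p$ and $W=W(k)$. All constants below are independent of $p$. Unless stated otherwise, we work over $k$.

**Step 2: Frobenius.** The lifting of $X$ gives the Deligne–Illusie isomorphism
$$\bigoplus_a\Omega_X^a[-a]\simeq \mathrm{Fr}_*\Omega_X^\bullet$$
in the derived category of $\mathcal O_X$-modules [DI]. Twisting by a line bundle $\alpha$ gives a $p$-linear bijection
$$\varphi:\bigoplus_aH^{n-a}(X,\Omega^a\otimes\alpha)\longrightarrow H^n_{\rm dR}(X,\alpha^p).$$
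Here $\alpha^p$ has its canonical connection. The same holds in every degree. If $\alpha,\alpha^p\in T^\circ$, a dimension count therefore shows that the Hodge spectral sequence for $\alpha^p$ degenerates.

For $p\mid q$, put
$$\mathbf H(q,m)=H^n(X\times T,\Omega^\bullet_{X\times T/T}\otimes\mathcal P^q\otimes L^m).$$
Pull back by the Frobenius of $T$, and apply the same isomorphism relative to $T$. This gives a $p$-linear map
$$\varphi:\bigoplus_aH^{n-a}(X\times T,\Omega^a\otimes\mathcal P^{q'}\otimes L^m)\longrightarrow\mathbf H(pq',pm),$$
which restricts to the previous one at closed points.

We need two lemmas, whose proofs are given at the end of the section.

**Lemma 4.2.** *Let $\alpha\in\Sigma(f)$ have order prime to $p$. Suppose $\alpha^{p^j}\in T^\circ(k)$ for $0\le j\le r$. There are non-zero subspaces $N_j\subset F^1H^n_{\rm dR}(X,\alpha^{p^j})$ with $\varphi(\operatorname{gr}_FN_j)=N_{j+1}$ for $0\le j<r$.*

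**Lemma 4.3.** *There is $\varepsilon>0$, independent of $p$, with the following property. Let $q>1$ be a power of $p$, and let $1\le m\le\varepsilon q^2$. If a class in $\mathbf H(q,m)$ lies in $F^1$ at the generic point of $T$, then it vanishes at that point.*

**Step 3: a matrix for Frobenius.** The dual of (2) shows that any generically zero class in
$$H^*(X\times T,\Omega^a\otimes\mathcal P^{-p}\otimes L^m),\qquad m\ge0,$$
is killed by $[p]^*s^2$. Indeed, this multiplication factors through the cohomology of ample line bundles on $T$, where a generically zero class is zero.

Now lift $[p]^*\theta_i$ to a de Rham class, one step of the Hodge filtration at a time. There are at most $n$ obstructions. Each is generically zero, by the degeneration in Step 2 and duality. So $[p]^*(s^{2n}\theta_i)$ lifts to a class
$$\widetilde\theta_i\in F^{n-a_i}\mathbf H(-p,(2n+1)p^2).$$
Define the matrix $\Phi$ by $\Phi_{ij}=\langle\varphi(\eta_j),\widetilde\theta_i\rangle$. Its entries are sections of $L^{e_0}$, where
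$$e_0=p+(2n+1)p^2\le(2n+2)p^2.$$

Suppose $\alpha,\alpha^p\in T^\circ$. Pairing with the $\widetilde\theta_i$ identifies $H^n_{\rm dR}(X,\alpha^p)$ with $k^r$, and the Hodge filtration with the filtration of Remark 2.3. On the graded space, these coordinates agree up to a common scalar with those of the basis $\eta_i(\alpha^p)$. The map $\varphi$ becomes $x\mapsto\Phi(\alpha)x^{(p)}$. In particular, $\Phi$ is generically invertible.

**Step 4: the dimension drops at each step.** Put $\Phi_j=[p^j]^*\Phi$ and $c=2r(2n+2)$. For $0\le j\le r$ we construct a subspace $S_j\subset k(T)^r$ of dimension $r-j$. It will have a Plücker vector $\xi_j$ with entries in $H^0(T,L^{m_j})$, where $m_j\le cp^{2j}$. Start with the whole space and $m_0=0$.

Let $j<r$. Contracting $\xi_j$ with coordinate forms gives a non-zero vector $x\in S_j$ with entries in $H^0(T,L^{m_j})$. Consider
$$w=\varphi\Big(\sum_i x_i\,[p^j]^*\eta_i\Big)\in\mathbf H(q,m),$$
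where
$$q=p^{j+1},\qquad m=p(m_j+p^{2j})\le\frac{c+1}{p}\,q^2.$$
Its generic coordinate vector is $\Phi_jx^{(p)}\ne0$. For $p>(c+1)/\varepsilon$, Lemma 4.3 shows that $w$ does not lie generically in $F^1$.

Let $S_j'$ be the $k(T)$-span of $\Phi_jS_j^{(p)}$. We have shown that some coordinate of weight zero is non-zero on $S_j'$. Let $\Pi_j$ be the hyperplane on which that coordinate vanishes, and set
$$S_{j+1}=\operatorname{gr}_F(S_j'\cap\Pi_j).$$
Obtain $\xi_{j+1}$ from $\xi_j$ by the three operations of Remark 2.3. Then
$$m_{j+1}=pm_j+(r-j)e_0p^{2j}\le cp^{2j+2},$$
as required. At the end, $S_r=0$ and $\xi_r$ is a non-zero section of $L^{m_r}$.

**Step 5: specialization.** Let $Y$ be the divisor of
$$\xi_r\prod_{j=0}^r[p^j]^*s.$$
It belongs to $|L^e|$ with $e\ll p^{2r}$. Suppose that $\alpha\in\Sigma(f)$ has order prime to $p$ and lies outside $Y$.

Since $\xi_r(\alpha)\ne0$, all earlier vectors in the construction are non-zero at $\alpha$. So the $\xi_j(\alpha)$ define subspaces $S_j(\alpha)\subset k^r$, related by the same three operations.

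Take the spaces $N_j$ of Lemma 4.2. We have $\operatorname{gr}_FN_0\subset S_0(\alpha)$. Also $N_{j+1}\subset F^1\subset\Pi_j$. By induction, $\operatorname{gr}_FN_j\subset S_j(\alpha)$ for all $j$. This gives $N_r=0$, a contradiction. ∎

*Proof of Lemma 4.2.* Let $d$ be the order of $\alpha$. Let $X'\to X$ be the pullback of $[d]$. It is étale over the model, so $X'$ is smooth and proper over $W$. Put
$$M=H^n_{\rm dR}(X'/W)/\text{torsion},\qquad \widetilde M=\sum_ap^{-a}F^aM.$$
We use the following facts, valid for $p>n+2$ [FM, Fa2, DI].

- The representation $H^n_{\text{ét}}(X'_{\overline K},\mathbb Q_p)$ is crystalline, with filtered Frobenius module $M[1/p]$.
- Each $F^aM$ is a direct summand, and Frobenius maps $\widetilde M$ bijectively onto $M$.
- Modulo $p$, the divided Frobenius maps are those of Deligne and Illusie.

The subspace $N^1H^n_{\text{ét}}$ is Galois-stable. After a finite extension, it is a quotient of $H^{n-2}_{\text{ét}}(Z)(-1)$, where $Z$ resolves a divisor of $X'$. So it corresponds to a weakly admissible submodule contained in $F^1M[1/p]$. Let $N$ be its intersection with $M$, with the induced filtration, and define $\widetilde N$ as above.

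Frobenius maps $\widetilde N$ into $N$. Weak admissibility equates the Hodge and Newton numbers, so this map is bijective. As $N/p\to M/p$ is injective, so is
$$\widetilde N/p\longrightarrow\widetilde M/p=\operatorname{gr}_F(M/p).$$
By dimension, its image is $\operatorname{gr}_F(N/p)$. Therefore $\varphi(\operatorname{gr}_F(N/p))=N/p$.

Decompose under $A[d]$. Frobenius sends the component indexed by $\beta$ to the one indexed by $\beta^p$. If $\beta$ reduces into $T^\circ$, its Hodge cohomology is free over $W$ and commutes with base change. The $\beta$-component of $M/p$ is then the filtered space $H^n_{\rm dR}(X,\beta)$.

The Deligne–Illusie map commutes with étale pullback, so on these components it is the map of Step 2. Take for $N_j$ the $\alpha^{p^j}$-component of $N/p$. It is non-zero for $j=0$ by hypothesis, and hence for every $j$. ∎

*Proof of Lemma 4.3.* Let $w$ be the class. After multiplying by $s$ if necessary, we may assume $p\nmid m$. The bundle $E=E_{q,m}$ inherits an integrable connection from $\mathcal P^q$, and
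$$\mathbf H(q,m)=H^n_{\rm dR}(X,f^*E).$$
Choose $\varepsilon$ small enough for Lemma 2.2 to apply to all $f_*\Omega_X^a$. Since $f$ is finite, Serre duality gives
$$H^j(X,\Omega^a\otimes f^*E)=0\qquad(j<n).$$
The edge map $H^n_{\rm dR}(X,f^*E)\to H^n(X,f^*E)$ is therefore injective. By (1), its target is
$$H^0(T,[q]^*\mathcal R\otimes L^m)\ \oplus\ f^*H^n(A,E).$$
The image of $w$ is generically zero, and $[q]^*\mathcal R$ is torsion-free. So this image equals $f^*y$ for some $y\in H^n(A,E)$. If $n<b$, then $y=0$ and we are done.

Suppose $n=b$. We have $f^*\nabla y=0$ in $H^n(X,\Omega^1\otimes f^*E)$. Pullback multiplies the Serre pairing by $\deg f$, which is prime to $p$. Hence $\nabla y=0$.

The bundles $\Omega_A^a\otimes E$ have cohomology only in degree $n$, so $y$ lifts to a class $\widetilde y\in H^n_{\rm dR}(A,E)$. Injectivity of the edge map gives $w=f^*\widetilde y$. Finally, $\widetilde y$ vanishes at the generic point of $T$, because a non-trivial element of $\operatorname{Pic}^0(A)$ has no cohomology. ∎

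## 5. Proof of Theorems 1.1 and 1.3

*Proof of Theorem 1.3.* If $n=b$, factor $f$ through the largest isogeny onto $A$ to which it lifts. This makes $f^*$ injective, and affects neither (R) nor the conclusions.

Next spread out $f$ over a variety over $\overline{\mathbb Q}$. By [No], every dense open subset of the base contains a closed point at which the geometric endomorphism ring of $A$ is unchanged. Abelian subvarieties are then unchanged too. We may choose the point so that finiteness and (R) persist.

Specialization can only enlarge $N^1$: a class supported on a divisor specializes to a class supported on its flat limit. We may therefore assume that $f$ is defined over a number field.

Let $X_d$ be the pullback of $X$ by $[d]$. The set $\Sigma(f)\cap T[d]$ consists of the characters of $A[d]$ occurring in $N^1H^n(X_d,\mathbb Q)\otimes\mathbb C$. This representation is rational, so the set is stable under powers prime to $d$. Its étale realization is Galois-stable, so the set is Galois-stable as well.

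Thus (GS) holds. Theorem 4.1 gives (GV), and Theorem 3.4 completes the proof. ∎

*Proof of Theorem 1.1.* Let $J_i$ be the Albanese variety of $C_i$, and $T_i$ its dual. Let $\Sigma\subset T_1\times T_2$ be the set of characters $\alpha$ of $\ell$-power order with $N^1H^2(C_1\times C_2,\alpha)\ne0$. By the Manin–Mumford theorem [Ra], its closure $\overline\Sigma$ is a finite union of torsion translates of abelian subvarieties.

We claim that no component of $\overline\Sigma$ surjects onto both $T_1$ and $T_2$. Suppose that $\tau+B$ does, where we may take $\tau\in\Sigma$. Let $A$ be the dual of $B$. The maps $J_i\to A$ have finite kernels, and they give morphisms $f_i:C_i\to A$. Let $X\to C_1\times C_2$ be the cyclic étale cover defined by $\tau$, and let $f:X\to A$ be its composite with $f_1+f_2$.

Condition (R) holds for $f$. Indeed,
$$H^i(X,\omega_X\otimes\beta)=\bigoplus_jH^i(C_1\times C_2,\omega\otimes\tau^j\beta).$$
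By Künneth, non-vanishing for $i=1$ forces one coordinate of some $\tau^j\beta$ to be trivial. This is a condition of codimension $g\ge2$ on $B$. For $i=2$ both coordinates must be trivial, which leaves finitely many $\beta$.

The set $\Sigma(f)$ contains $(\Sigma-\tau)\cap B$. This is a Zariski dense subset of $B$ consisting of points of $\ell$-power order. By Theorem 1.3(1), $f$ is not finite.

So $f_1+f_2$ contracts a curve. Both $f_i$ are non-constant, so this curve dominates both factors. Hence $f_1(C_1)$ is a translate of $-f_2(C_2)$.

A translate of $f_i(C_i)$ generates an abelian subvariety of dimension $g$, so its normalization has genus at least $g$. By Riemann–Hurwitz, $f_i$ is birational onto its image. Thus $C_1\cong C_2$, contrary to hypothesis. This proves the claim.

It follows that
$$\Sigma\subset(Z_1\times T_2)\cup(T_1\times Z_2),$$
where $Z_i$ is a finite union of proper closed subgroups of $T_i$. Decompose by characters of the deck group, up to isogeny:
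$$\operatorname{Jac}C_i[m]\sim Q_i\times R_i.$$
Here $Q_i$ accounts for the characters in $Z_i$, and $R_i$ for the others. The set $Z_i$ has $O(m^{2g-2})$ points killed by $m$, and each contributes at most $2g$ to $H^1$. So $\dim Q_i=O(m^{2g-2})$.

A non-zero homomorphism $R_1\to R_2$ would give a non-zero divisor class on $C_1[m]\times C_2[m]$ lying in $H^1(R_1)\otimes H^1(R_2)$. Its eigencomponents are supported on divisors. One of them would give a point of $\Sigma$ with both coordinates outside the $Z_i$, which is impossible.

Therefore $R_1$ and $R_2$ have no common simple factor. Any common isogeny factor of the two Jacobians has dimension at most $\dim Q_1+\dim Q_2$. ∎

*Proof of Corollary 1.2.* The dimension of $\operatorname{Jac}C[m]$ determines the genus, so Theorem 1.1 gives the first assertion. For the second, any isomorphism of fundamental groups or of their completions matches $C_1[m]$ with $C_2[m]$. ∎

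*Proof of Corollary 1.4.* (1) The cohomology of $X'$ is a sum of spaces $H^i(X,\alpha)$ over distinct characters $\alpha$. For $i=n$, use Theorem 1.3(2). For $i\ne n$, these spaces vanish generically by [LMW, Theorem 1.1], applied to the perverse sheaf $f_*\mathbb C_X[n]$. Their jump loci in $T$ are finite unions of translates of abelian subvarieties [Sim], so they are finite.

(2) Suppose no divisor is contracted to a point, so that all fibres of $f$ have codimension at least two. The fibre components of codimension exactly two form a family of dimension at most two. If $\dim X\ge3$, containing one of them imposes at least four conditions on a cubic hypersurface section. A general such section therefore again has fibres of codimension at least two.

Repeating this, we reach a smooth surface $S$ finite over $A$. By the Lefschetz theorem, $\operatorname{NS}(X')_{\mathbb Q}$ injects into $\operatorname{NS}(S')_{\mathbb Q}$, and (1) applies.

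Conversely, suppose a prime divisor $D$ is contracted to a point. On a general complete intersection surface $S$, the map $f$ is generically finite, so $D\cap S$ has negative self-intersection. The preimage of $D$ in $X'$ consists of $\deg(X'/X)$ disjoint copies of $D$. Restriction to $S'$ shows that their classes are independent. ∎

## 6. Examples

**Example 6.1.** Howe [Ho] constructs non-isomorphic curves with isomorphic unpolarized Jacobians. By Theorem 1.1, for any such pair the Jacobians of $C_1[2^j]$ and $C_2[2^j]$ share a proportion at most $O(4^{-j})$ of their dimension. The genus hypothesis is needed, since every étale cover of an elliptic curve is isogenous to it.

**Example 6.2.** Let $\Theta$ be a smooth theta divisor in a simple principally polarized abelian threefold, and put $\Theta_m=[m]^{-1}\Theta$. Then $h^{1,1}(\Theta_m)=4m^6+6$, whereas the Picard number of $\Theta_m$ is bounded. No generality is required of the threefold, which may have complex multiplication.

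**Example 6.3.** Let $C$ have genus at least two and Jacobian $J$. For every torsion character $\alpha$, the identity of $H^1(C,\alpha)$ gives a non-zero element of $N^1H^2(C\times C,(\alpha,\alpha^{-1}))$. The embedding $C\times C\subset J\times J$ thus shows that simplicity is needed in Theorem 1.3(2). The difference map $C\times C\to J$, which contracts the diagonal, shows that finiteness of $f$ is needed in Theorem 1.3(1).
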